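\documentclass[10pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[colorlinks,linkcolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\NS}{\mathbb{S}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\scal}{\operatorname{scal}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Met}{\mathscr{M}}
\newcommand{\Sig}{\mathscr{S}}
\newcommand{\Form}{\mathscr{F}}
\newcommand{\eps}{\varepsilon}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\begin{document}

\title{The signature of the Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
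\subjclass[2020]{Primary: 53C21, 53C23.}
\keywords{Ricci curvature, signature, $h$--principle, flexibility}

\begin{abstract}
We solve the existence and classification problems for Riemannian metrics whose Ricci tensor is non-degenerate of a given indefinite signature. On any manifold of dimension at least three, closed or not, these metrics satisfy a complete and $C^1$--dense $h$--principle. In particular, a non-degenerate symmetric tensor that is not positive definite is always homotopic to a Ricci tensor. As an application, every $n$--manifold with $n\geq 3$ has a complete metric with at least $n-1$ positive Ricci eigenvalues at each point.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a connected smooth manifold without boundary, of dimension $n\geq 3$. The Ricci curvature $\Ric(g)$ of a Riemannian metric $g$ is a symmetric bilinear form on $TM$. We say that such a form has \emph{signature} $(p,q)$, where $p+q=n$, if it has $p$ positive and $q$ negative eigenvalues at every point. D.~DeTurck \cite{DeT} proved that any form of this kind is locally a Ricci tensor. The global statement is false \cite{DK}, and one is led to a coarser question: which signatures, and which homotopy classes of non-degenerate forms, are realised by Ricci tensors on $M$?

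The two definite signatures have shaped much of Riemannian geometry. Positive Ricci curvature restricts the topology of a closed manifold, starting with the finiteness of its fundamental group \cite{My}. Negative Ricci curvature does not. This was shown by L.Z.~Gao and S.-T.~Yau \cite{GY} in dimension three, and J.~Lohkamp \cite{Lo} proved that every manifold of dimension $n\geq3$ has a complete metric with $\Ric<0$.

The other $n-1$ signatures have been studied mostly for homogeneous metrics, where there are algebraic constraints. For instance, the classification of J.~Milnor \cite{Mi} shows that no left-invariant metric on a $3$--dimensional Lie group has Ricci signature $(2,1)$; see \cite{AL} for nilpotent groups. For general metrics there is one evident obstruction, since the negative eigenspaces form a distribution of rank $q$. If $M$ is open, M.~Gromov's $h$--principle for open invariant relations \cite{Gr,EM} shows that there is no other, but it gives no control on completeness. That theorem does not apply to closed manifolds. Neither does the convex integration theorem for ample relations, because this relation is not ample (see the Appendix). To the best of our knowledge, no general existence result was available for closed manifolds.

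In this article we answer the question for all indefinite signatures and all manifolds.

\subsection{Main Results}

We fix a reference metric on $M$, with Levi-Civita connection $\nabla$. All norms are taken with respect to it, and bilinear forms carry the operator norm. Given a positive continuous function $\eps$ on $M$, a metric $g'$ is said to be \emph{$\eps$--close} to $g$ if
\[ |g'-g|+|\nabla(g'-g)|+|\scal(g')-\scal(g)|<\eps \]
at every point. We begin with existence:

\begin{theorem}\label{thm:existence}
Let $n\geq3$ and $p,q\geq1$. Let $g$ be any metric on $M$, $R$ any symmetric form of signature $(p,q)$, and $\eps$ a positive continuous function. Then there is a metric $g'$, $\eps$--close to $g$, such that $\Ric(g')$ has signature $(p,q)$ and is homotopic to $R$ through forms of this signature.

If $R=\Ric(g)$ near a closed subset $A\subset M$, one can take $g'=g$ near $A$.
\end{theorem}

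If $g$ is complete and $\eps$ is small, then $g'$ is complete. Hence $M$ has a complete metric of Ricci signature $(p,q)$, with $p,q\geq1$, if and only if it has a distribution of rank $q$. Together with Lohkamp's theorem, this shows that the positive definite signature is the only one with obstructions beyond bundle theory.

The classification is equally flexible. Write $\Met_{p,q}(M)$ for the space of metrics of Ricci signature $(p,q)$ and $\Sig_{p,q}(M)$ for the space of symmetric forms of signature $(p,q)$, both with the weak $C^\infty$--topology. The latter is homotopy equivalent to the space of distributions of rank $q$.

\begin{theorem}\label{thm:main}
Let $n\geq3$ and $p,q\geq1$. Then the map
\[ \Ric:\Met_{p,q}(M)\longrightarrow\Sig_{p,q}(M) \]
is a weak homotopy equivalence.
\end{theorem}

The construction also controls the eigenvalues, and not just their signs. For a subbundle $E\subset TM$, let $g_E$ be the form that equals $g$ on $E$ and has the $g$--orthogonal complement of $E$ as its kernel.

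\begin{theorem}\label{thm:eigenvalues}
Let $(M,g)$ be closed, of dimension $n\geq3$. Consider an orthogonal splitting $TM=E_1\oplus\dots\oplus E_m$ and real numbers $\mu_i$ with $\sum_i\mu_i\rk(E_i)=0$. Then, for each $\eps>0$, there are a metric $g'$ that is $\eps$--close to $g$ and a $g'$--orthogonal splitting $TM=E_1'\oplus\dots\oplus E_m'$, homotopic to the given one, such that
\[ \Big|\Ric(g')-\Ric(g)-\sum_i\mu_i\,g'_{E_i'}\Big|<\eps. \]
\end{theorem}

For example, a flat $3$--torus is a $C^1$--limit of metrics whose Ricci eigenvalues converge uniformly to $(1,1,-2)$.

We single out two consequences. The first says that lower Ricci bounds lose all their topological content as soon as one eigenvalue is exempted.

\begin{corollary}\label{cor:allButOne}
Let $n\geq3$ and $\Lambda>0$. Every metric on $M$ can be approximated, in the fine $C^1$--topology, by metrics that have at least $n-1$ Ricci eigenvalues greater than $\Lambda$ at each point.
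\end{corollary}

The second determines which open, scale-invariant conditions on the Ricci eigenvalues are $C^1$--dense.

\begin{corollary}\label{cor:cones}
Let $M$ be closed and parallelisable, with $n\geq3$. Let $\Omega\subset\R^n$ be an open set invariant under permutations and positive dilations. The metrics whose Ricci eigenvalues lie in $\Omega$ at every point are $C^1$--dense among all metrics if and only if $\Omega$ meets the hyperplane $\{\lambda_1+\dots+\lambda_n=0\}$.
\end{corollary}

The proofs rest on a single local move. The trace-free part of a symmetric form on a $2$--plane is a complex number. A rapid oscillation of the metric in a third direction can increase the modulus of this number at will, at the cost of making its argument oscillate. If the form is indefinite on the plane, its eigenvalues are pushed away from zero. Each such \emph{twist} determines the plane for the next one, and after $n$ twists all the eigenvalues are so large that a given error term cannot change their signs.

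The analytic tools are classical. The oscillation is the Bessel-type corrugation from the Nash--Kuiper theorem \cite{Na,Ku}, in the form used in \cite{BJLT,CDS}, and the use of successive frequencies on a cover of bounded multiplicity is due to Nash. Other non-ample relations have been treated by iterated corrugations in \cite{Gr,MP}, and corrugations were applied to scalar curvature in \cite{ART}. The three theorems are proven from scratch; in particular, they do not depend on \cite{Lo}.

Section \ref{sec:twisting} constructs the twist. Section \ref{sec:hprinciple} contains the proofs of Theorems \ref{thm:existence} and \ref{thm:main}. Theorem \ref{thm:eigenvalues} and the two corollaries are proven in Section \ref{sec:applications}. The Appendix discusses the limits of this flexibility.

\section{Ricci curvature and twisting}\label{sec:twisting}

In this section we compute the effect of a rapid oscillation on the Ricci tensor, and we use it to prove the key Proposition \ref{prop:twist}.

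\subsection{Families and boxes}

Throughout, the parameter space $K$ is a closed Euclidean disc, possibly a point. A \emph{family} of tensor fields is defined on an open subset of $M\times K$, is smooth along $M$, and has all its derivatives along $M$ jointly continuous. Derivatives and curvatures are always taken along $M$. Homotopies are families with an extra parameter $t\in[0,1]$. All the objects in Sections \ref{sec:twisting} and \ref{sec:hprinciple} are families unless we say otherwise.

A \emph{box} is an open set $U=B\times O\subset M\times K$, where $B$ is a round ball with compact closure in a chart of $M$, and $O$ is the intersection of $K$ with an open Euclidean ball. Every compact subset of a box $U$ lies in a smaller box whose closure is contained in $U$. Boxes are contractible, so any subbundle of $T^*M$ over a box has a continuous frame. If the subbundle is a family, we can approximate this frame by smooth covector fields and project back, obtaining a frame that is a family too.

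A homotopy of metrics $g_t$ is \emph{$\eps$--small} if every $g_t$ is $\eps$--close to $g_0$. It is \emph{supported in} $U$ if it is constant outside a compact subset of $U$.

\subsection{Corrugations}

In local coordinates the Ricci tensor reads
\begin{equation}\label{eq:ricci}
\Ric(g)_{ij}=\tfrac12 g^{kl}\big(\partial_k\partial_ig_{jl}+\partial_k\partial_jg_{il}-\partial_k\partial_lg_{ij}-\partial_i\partial_jg_{kl}\big)+P_{ij}(g,\partial g),
\end{equation}
with $P_{ij}$ smooth. For an inner product $g$ and a covector $\alpha\neq0$, consider the symmetric forms that are trace-free and contain the dual vector $\alpha^\sharp$ in their kernel. We write $\pi_{g,\alpha}$ for the $g$--orthogonal projection onto this subspace. It depends smoothly on $(g,\alpha)$.

\begin{lemma}\label{lem:corrugation}
Let $g$ be a metric and $\varphi$ a function on a box $U$, with $d\varphi\neq0$. Let $\gamma_t(y,\theta)$ be a homotopy of symmetric forms, where $y\in U$, that also depends smoothly on $\theta\in\R/2\pi\Z$. Assume that it has mean zero in $\theta$, and that it vanishes for $t=0$ and for $y$ outside a compact set $L\subset U$.

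Then, for each $\eps>0$ and all large $N$, there is an $\eps$--small homotopy $g_t$, with $g_0=g$ and constant outside $L$, such that
\[ \big|\Ric(g_t)-\Ric(g)-\pi_{g,d\varphi}\,\gamma_t(y,N\varphi(y))\big|<\eps. \]
\end{lemma}

\begin{proof}
Since $\gamma_t$ has mean zero, there is a unique periodic $H_t(y,\theta)$ of mean zero with
\[ H_t'':=\partial_\theta^2H_t=-2\,|d\varphi|_g^{-2}\,\pi_{g,d\varphi}\gamma_t. \]
It vanishes for $t=0$ and outside $L$. Set $g_t=g+N^{-2}H_t(y,N\varphi(y))$. Uniformly in $y$ and $t$, the difference $g_t-g$ is $O(1/N)$ in the $C^1$--norm, and
\[ \partial_k\partial_l(g_t-g)=\partial_k\varphi\,\partial_l\varphi\,H_t''+O(1/N). \]
In particular $g_t$ is a metric for large $N$, and its second derivatives are bounded independently of $N$. Write $v$ for the $g$--gradient of $\varphi$. Equation (\ref{eq:ricci}) shows that, up to $O(1/N)$, the difference $\Ric(g_t)-\Ric(g)$ equals
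\[ \tfrac12\Big(d\varphi\otimes H_t''(v,\cdot)+H_t''(v,\cdot)\otimes d\varphi-|d\varphi|_g^2H_t''-(\tr_gH_t'')\,d\varphi\otimes d\varphi\Big). \]
All terms but the third vanish, and what remains is $\pi_{g,d\varphi}\gamma_t$. This form is trace-free, so $\scal(g_t)-\scal(g)=O(1/N)$ as well.
\end{proof}

\subsection{Twisting in a plane}

The mean of $\theta\mapsto e^{i\sigma\sin\theta}$ is the Bessel function $J_0(\sigma)$. Let $\sigma_0$ be its first positive zero. On $(-\sigma_0,\sigma_0)$ the function $1/J_0(\sigma)-1=\sigma^2/4+O(\sigma^4)$ is even, has positive derivative for $\sigma>0$, and tends to infinity at the endpoints. Its odd square root is therefore a diffeomorphism onto $\R$. We denote the inverse by $\sigma(r)$ and we set
\[ w(r,\theta)=(1+r^2)\,e^{i\sigma(r)\sin\theta}. \]
This function is smooth and satisfies
\begin{equation}\label{eq:loop}
w(0,\theta)=1,\qquad |w(r,\theta)|=1+r^2,\qquad \frac1{2\pi}\int_0^{2\pi}w(r,\theta)\,d\theta=1.
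\end{equation}

Given two orthonormal covectors $a,b$, we parametrise the trace-free symmetric forms in $a$ and $b$ by
\[ \Sigma(u)=\operatorname{Re}\big(u\,(a+ib)\otimes(a+ib)\big),\qquad u\in\C. \]
The map $\Sigma$ is $\R$--linear and, as a $2\times2$ matrix, $\Sigma(u)$ has eigenvalues $\pm|u|$. Note that the following statement makes no integrability assumption on $a$ and $b$.

\begin{proposition}\label{prop:twist}
Let $n\geq3$. On a box $U$, consider a metric $g$, two $g$--orthonormal covector fields $a,b$, a function $z:U\longrightarrow\C\setminus\{0\}$, and a compactly supported function $s:U\longrightarrow\R$.

Then, for each $\eps>0$, there is a homotopy $(g_t,z_t)$ starting at $(g,z)$, and constant outside $\supp(s)$, such that:
\begin{itemize}
\item[-] $g_t$ is $\eps$--small,
\item[-] $|z|\leq|z_t|\leq|z|+s^2$ for all $t$, and $|z_1|=|z|+s^2$,
\item[-] $|\Ric(g_t)-\Ric(g)-\Sigma(z_t-z)|<\eps$ for all $t$.
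\end{itemize}
\end{proposition}

\begin{proof}
Write $U=B\times O$ and $L=\supp(s)$, which we may assume non-empty. Let $A$ be the maximum of $|z|+s^2$ on $L$. Since $n\geq3$, there is a nowhere zero covector field $\xi$ on $U$ that is $g$--orthogonal to $a$ and $b$. Then $\pi_{g,\xi}\Sigma(u)=\Sigma(u)$ for all $u$. By compactness there is $\delta\in(0,\eps)$ such that, at all points of $L$,
\begin{equation}\label{eq:tilt}
|h-g|<\delta,\quad|\alpha-\xi|<\delta\quad\Longrightarrow\quad|\pi_{h,\alpha}\Sigma(u)-\Sigma(u)|\leq\frac{\eps\,|u|}{2^{n+2}A}.
\end{equation}

In the chart containing $B$, consider the open cubes of side $2\ell$ centred at the points of $\ell\Z^n$. Each point lies in at most $2^n$ of them. Let $C_1,\dots,C_m$ be those that meet the projection of $L$ to $B$, and let $x_j$ be their centres. For small $\ell$ they are contained in $B$. Choose smooth functions $\chi_j$, compactly supported in $C_j$, with $\sum_j\chi_j^2=1$ on $L$. Define
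\[ \varphi_j(x,k)=\sum_i\xi_i(x_j,k)\,x^i,\qquad(x,k)\in B\times O. \]
The differential $d\varphi_j$ never vanishes. By uniform continuity we can fix $\ell$ so small that $|d\varphi_j-\xi|<\delta$ on $L\cap(C_j\times O)$ for all $j$.

We now perform $m$ steps, starting from $(g^0,z^0)=(g,z)$. Given $(g^{j-1},z^{j-1})$, put
\begin{gather*}
r_t=t\,\chi_j\,s\,|z^{j-1}|^{-1/2},\qquad z^j_t=z^{j-1}\,w(r_t,N_j\varphi_j),\\
\gamma_t=\Sigma\big(z^{j-1}\,(w(r_t,\theta)-1)\big).
\end{gather*}
By Equation (\ref{eq:loop}), $\gamma_t$ has mean zero, and it vanishes for $t=0$ and outside $\supp(\chi_js)$. Apply Lemma \ref{lem:corrugation} to $g^{j-1}$, $\varphi_j$ and $\gamma_t$, with tolerance $\delta/2m$. This fixes the frequency $N_j$ and yields a homotopy $g^j_t$. We let $(g^j,z^j)$ be the endpoint of $(g^j_t,z^j_t)$.

Let $(g_t,z_t)$ be the concatenation of these steps. It is $\delta$--small, which gives the first property and shows that (\ref{eq:tilt}) applies at every step. The second property holds because $|z^j_t|=|z^{j-1}|+t^2\chi_j^2s^2$. For the third, note that $\gamma_t(y,N_j\varphi_j)=\Sigma(z^j_t-z^{j-1})$ and $|z^j_t-z^{j-1}|\leq2A$. Therefore
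\[ \big|\Ric(g^j_t)-\Ric(g^{j-1})-\Sigma(z^j_t-z^{j-1})\big|<\frac{\delta}{2m}+\frac{\eps}{2^{n+1}}, \]
and the left-hand side vanishes outside $C_j\times O$. A given point is affected by at most $\min(m,2^n)$ steps, so the total error is less than $\delta/2+\eps/2<\eps$.
\end{proof}

\section{$h$--principle for indefinite Ricci curvature}\label{sec:hprinciple}

In this section $n\geq3$ and $p,q\geq1$. We first use twisting to make all the eigenvalues of a formal solution large on a box (Subsection \ref{ssec:amplification}). We then deduce a parametric and relative statement (Subsection \ref{ssec:defect}) that contains both Theorem \ref{thm:existence} and Theorem \ref{thm:main}.

\subsection{Formal solutions}

It is convenient to record a formal solution through its failure to be genuine.

\begin{definition}
A \textbf{formal solution} is a pair $(g,D)$, consisting of a metric and a symmetric form, such that $R=\Ric(g)+D$ has signature $(p,q)$. The form $D$ is its \textbf{defect}.

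A homotopy $g_t$ with $g_0=g$ is \textbf{admissible} if $(g_t,D)$ is a formal solution for all $t$.
\end{definition}

The defect stays fixed during an admissible homotopy. Since the signature of a non-degenerate form is locally constant, admissibility only requires $\Ric(g_t)+D$ to remain non-degenerate.

We will measure progress using the inverse $Q=R^{-1}$, a symmetric form on $T^*M$ of signature $(p,q)$. We call it the \emph{inverse form} of $(g,D)$. Our aim is to make it small.

Two operations from linear algebra will be needed. First, the reference metric splits any symmetric form uniquely as $Q=Q_+-Q_-$, where $Q_\pm$ are positive semidefinite and have orthogonal ranges. These \emph{positive and negative parts} depend continuously on $Q$, also at degenerate forms, and $|Q|=\max(|Q_+|,|Q_-|)$. Among non-degenerate forms they depend smoothly on $Q$, and so do the positive and negative eigenspaces.

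Secondly, suppose that a form $Q$ is non-degenerate on a subspace $\Pi$. The \emph{Schur complement} $Q/\Pi$ is the form that contains $\Pi$ in its kernel and agrees with $Q$ on the $Q$--orthogonal complement of $\Pi$. For the line spanned by $\eta$ this is
\[ Q/\eta=Q-\frac{Q(\eta,\cdot)\otimes Q(\eta,\cdot)}{Q(\eta,\eta)}. \]
If $A$ is positive semidefinite and $A(\eta,\eta)>0$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:schur}
0\leq A/\eta\leq A,\qquad\ker(A/\eta)=\ker(A)\oplus\R\eta.
\end{equation}

\subsection{Amplification}\label{ssec:amplification}

A strong twist replaces the inverse form by a Schur complement, up to a small error:

\begin{lemma}\label{lem:schur}
Let $(g,D)$ be a formal solution with inverse form $Q$. Let $U$ be a box, $L\subset U$ a compact set, and $\Pi\subset T^*M$ a subbundle of rank two over $U$ on which $Q$ has signature $(1,1)$.

Then, for each $\eps>0$, there is an $\eps$--small admissible homotopy supported in $U$ whose final inverse form $Q'$ satisfies $|Q'-Q/\Pi|<\eps$ on $L$.
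\end{lemma}

\begin{proof}
Choose a $g$--orthonormal coframe on $U$ whose first two elements $a,b$ span $\Pi$. Write $R=\Ric(g)+D$ and $Q$ as block matrices $(R_{ij})$ and $(Q_{ij})$, where the index $1$ refers to $a,b$ and the index $2$ to the remaining covectors. Since $\det R_{22}=\det R\cdot\det Q_{11}$, the block $R_{22}$ is invertible, and
\[ S:=R_{11}-R_{12}R_{22}^{-1}R_{21}=Q_{11}^{-1}. \]
Write $S=\tau I+\Sigma(z)$. Its eigenvalues $\tau\pm|z|$ have opposite signs, so $|z|>|\tau|$. In particular, $z$ has no zeros.

For $u\in\C$ with $|u|\geq|z|$, consider $R[u]=R+\Sigma(u-z)$. It differs from $R$ only in the block $R_{11}$, and the matrix $S$ gets replaced by $\tau I+\Sigma(u)$, which is invertible. Hence $R[u]$ is non-degenerate, with inverse
\begin{equation}\label{eq:inverse}
R[u]^{-1}=\begin{pmatrix}0&0\\0&R_{22}^{-1}\end{pmatrix}+F^{T}\big(\tau I+\Sigma(u)\big)^{-1}F,\qquad F=\begin{pmatrix}I&-R_{12}R_{22}^{-1}\end{pmatrix}.
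\end{equation}
Taking $u=z$ we see that the $Q$--orthogonal complement of $\Pi$ is $\ker F$. It follows that the first summand in Equation (\ref{eq:inverse}) is $Q/\Pi$. The second summand tends to zero as $|u|\to\infty$, uniformly on $L$. We can thus choose a function $s$, compactly supported in $U$, such that
\[ |R[u]^{-1}-Q/\Pi|<\eps/2\quad\text{on $L$, whenever }|u|=|z|+s^2. \]

The forms $R[u]$ over $\supp(s)$, with $|z|\leq|u|\leq|z|+s^2$, make up a compact set of non-degenerate forms. There is then $\delta\in(0,\eps)$ such that any form within $\delta$ of one of them is non-degenerate, and the two inverses are within $\eps/2$. Proposition \ref{prop:twist}, with tolerance $\delta$, provides a homotopy with $|\Ric(g_t)+D-R[z_t]|<\delta$. It has the required properties.
\end{proof}

The form $Q/\Pi$ is degenerate, but $Q'$ is not: it still has signature $(p,q)$. This is what allows us to iterate. Even when $q=1$, each twist leaves a negative direction with which to pair the next positive one.

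\begin{lemma}\label{lem:oneSide}
Let $(g,D)$ be a formal solution with inverse form $Q$, and let $U$ be a box. For each compact $L\subset U$ and each $\eps>0$, there is an $\eps$--small admissible homotopy supported in $U$ whose final inverse form $Q'$ satisfies
\[ |Q'_+|<\eps,\qquad|Q'_-|<|Q_-|+\eps\qquad\text{on }L. \]
The same holds with the two signs exchanged.
\end{lemma}

\begin{proof}
Let $\eta_1,\dots,\eta_p$ be a frame over $U$ of the positive eigenspace of $Q$. Define
\[ A_0=Q_+,\qquad A_j=A_{j-1}/\eta_j,\quad j=1,\dots,p. \]
By Equation (\ref{eq:schur}), $A_j$ is positive semidefinite and its kernel is spanned by $\eta_1,\dots,\eta_j$ and the negative eigenspace of $Q$. Hence $A_{j-1}(\eta_j,\eta_j)>0$, the recursion makes sense, and $A_p=0$. We prove the following claim by induction on $j$; the case $j=p$ is the Lemma.

\smallskip
\emph{For each compact $L\subset U$ and each $\eps>0$, there is an $\eps$--small admissible homotopy supported in $U$ after which $|Q'_+-A_j|<\eps$ and $|Q'_-|<|Q_-|+\eps$ on $L$.}
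\smallskip

For $j=0$ we take the constant homotopy. For $j\geq1$, choose a box $U'\supset L$ with closure in $U$. Apply the claim for $j-1$ to $\overline{U'}$, with tolerance $\delta<\eps/2$, and let $Q'$ be the resulting inverse form. If $\delta$ is small enough, then
\[ Q'_+(\eta_j,\eta_j)>0,\qquad|Q'_+/\eta_j-A_j|<\eps/2\qquad\text{on }\overline{U'}. \]
Let $\eta$ be the orthogonal projection of $\eta_j$ to the positive eigenspace of $Q'$. Since $q\geq1$ and $U'$ is a box, the negative eigenspace of $Q'$ has a nowhere zero section $\zeta$ over $U'$. We have
\[ Q'(\eta,\cdot)=Q'_+(\eta_j,\cdot),\qquad Q'(\zeta,\cdot)=-Q'_-(\zeta,\cdot), \]
and so $Q'(\eta,\eta)>0$, $Q'(\zeta,\zeta)<0$ and $Q'(\eta,\zeta)=0$. Thus $Q'$ has signature $(1,1)$ on $\Pi=\langle\eta,\zeta\rangle$, and
\[ Q'/\Pi=Q'_+/\eta_j-Q'_-/\zeta. \]
By Equation (\ref{eq:schur}), the two forms on the right are positive semidefinite and bounded by $Q'_+$ and $Q'_-$, respectively. Their ranges are therefore orthogonal, so they are the positive and negative parts of $Q'/\Pi$. The first is within $\eps/2$ of $A_j$, and the second has norm less than $|Q_-|+\eps/2$.

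Now apply Lemma \ref{lem:schur} to $\Pi$ over $U'$. Taking positive and negative parts is uniformly continuous on compact sets. Hence, for a small enough tolerance, the new inverse form satisfies the claim for $j$ on $L$, and the concatenated homotopy is $\eps$--small.

The argument is symmetric in the two signs, because $p\geq1$ as well.
\end{proof}

Applying Lemma \ref{lem:oneSide} once for each sign, with tolerance $\eps/2$, we obtain:

\begin{proposition}\label{prop:amplification}
Let $(g,D)$ be a formal solution, $U$ a box, $L\subset U$ a compact set, and $\eps>0$. Then there is an $\eps$--small admissible homotopy supported in $U$ whose final inverse form has norm less than $\eps$ on $L$.\hfill$\Box$
\end{proposition}

\subsection{Removing the defect}\label{ssec:defect}

Amplifying in one box may spoil the estimate obtained in another. This does no harm, because each estimate is used immediately, and later amplifications do not alter the defect.

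\begin{proposition}\label{prop:defect}
Let $(g,D)$ be a formal solution and $T$ a symmetric form, both defined over $M\times K$. Let $V$ be an open neighbourhood of $\supp(T)$ and $\eps$ a positive continuous function on $M$.

Then there is a homotopy of formal solutions $(g_t,D_t)$, starting at $(g,D)$ and constant outside $V$, such that $g_t$ is $\eps$--small and $D_1=D-T$.
\end{proposition}

\begin{proof}
Cover $\supp(T)$ by boxes $U_1,U_2,\dots$ contained in $V$ and forming a locally finite collection in $M\times K$. Choose functions $\psi_i$ with values in $[0,1]$, compactly supported in $U_i$, whose sum is $1$ on $\supp(T)$.

At the $i$th step we first apply Proposition \ref{prop:amplification} in $U_i$, with tolerance below $2^{-i}\min_{\overline{U_i}}\eps$, so as to achieve $|Q|\,|T|<1$ on $\supp(\psi_i)$. Here $Q=R^{-1}$ is the inverse form of the resulting formal solution. Then $R-t\psi_iT$ is non-degenerate for all $t\in[0,1]$. We can therefore subtract $\psi_iT$ from the defect by a linear homotopy of formal solutions, keeping the metric fixed.

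Run the $i$th step during the interval $[1-2^{1-i},1-2^{-i}]$. By local finiteness, each compact set is affected by finitely many steps. The concatenation thus extends to $t=1$, where the defect is $D-\sum_i\psi_iT=D-T$.
\end{proof}

\subsection{Proof of Theorems \ref{thm:existence} and \ref{thm:main}}

\begin{proof}[Proof of Theorem \ref{thm:existence}]
Let $K$ be a point and set $D=T=R-\Ric(g)$. In the relative case $\supp(T)$ is disjoint from $A$, and we choose $V$ with closure disjoint from $A$. Apply Proposition \ref{prop:defect} and let $g'=g_1$. The forms $\Ric(g_t)+D_t$ have signature $(p,q)$ and connect $R$ with $\Ric(g')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\Form$ be the space of formal solutions. The map $(g,D)\mapsto(g,\Ric(g)+D)$ identifies it with the product of $\Sig_{p,q}(M)$ and the convex space of all metrics. It is then enough to show that the inclusion of $\Met_{p,q}(M)=\{D=0\}$ into $\Form$ is a weak homotopy equivalence.

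Consider a map $(K,\partial K)\longrightarrow(\Form,\Met_{p,q}(M))$, that is, a family $(g,D)$ with $D=0$ over $\partial K$. After a radial reparametrisation we may assume that $D=0$ over a collar of $\partial K$. Apply Proposition \ref{prop:defect} with $T=D$ and $V=M\times(K\setminus\partial K)$. This deforms the map into $\Met_{p,q}(M)$, relative to $\partial K$. Since this holds for discs of all dimensions, including zero, the inclusion is a weak homotopy equivalence.
\end{proof}

\begin{remark}
The homotopies we constructed barely change the scalar curvature. The same proof then shows that, for $M$ closed, the space of metrics with $\scal>0$ and Ricci signature $(p,q)$ is weakly equivalent to the product of $\Sig_{p,q}(M)$ and the space of all metrics with $\scal>0$.\hfill$\blacksquare$
\end{remark}

\section{Applications}\label{sec:applications}

In this section there are no parameters, so boxes are balls in $M$.

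\subsection{Possible signatures}

Let $M$ be closed. It has a line field if and only if $\chi(M)=0$, so this condition characterises the existence of metrics of Ricci signature $(n-1,1)$, and also of signature $(1,n-1)$. If $M$ is parallelisable, every indefinite signature occurs.

In dimension three the list is now complete. Every closed $3$--manifold has metrics of Ricci signatures $(2,1)$, $(1,2)$ and, by \cite{GY,Lo}, $(0,3)$. Signature $(3,0)$ occurs exactly on spherical space forms \cite{Ha}. Moreover, $\NS^3$ has infinitely many homotopy classes of line fields, so Theorem \ref{thm:main} shows that $\Met_{2,1}(\NS^3)$ and $\Met_{1,2}(\NS^3)$ have infinitely many path components.

\subsection{Positivity outside one direction}

If the smallest eigenvalue is allowed to change sign, the Euler characteristic is no longer an obstruction.

\begin{proof}[Proof of Corollary \ref{cor:allButOne}]
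Take normal coordinates for $g$ at a point $o$, and a cut-off function $\chi$ equal to $1$ near the origin. Replace $g$ by $e^{2u}g$, where $u=-c|x|^2\chi(x/r)$. This adds $4(n-1)c\,g$ to the Ricci tensor at $o$, and the change has $C^1$--norm $O(cr)$. Choosing $c$ large and then $r$ small, we may assume that $\Ric(g)>2\Lambda g$ on a closed ball $B_2$. Fix smaller concentric closed balls $B_0\subset B_1\subset B_2$, each in the interior of the next.

Since $M$ is connected, there is a $1$--form $\alpha$ whose zeros all lie in the interior of $B_0$. Put $S=-2\Lambda g-C\,\alpha\otimes\alpha$. For a large constant $C$, the form $\Ric(g)+S$ is positive on $\ker\alpha$ and negative on $\alpha^\sharp$ at all points of $B_2\setminus B_0$. These two conditions are convex, they imply signature $(n-1,1)$, and they are satisfied by $g-2\,\alpha\otimes\alpha/|\alpha|_g^2$ on $M\setminus B_0$. A partition of unity then yields a form $R$ of signature $(n-1,1)$ on $M\setminus B_0$ that equals $\Ric(g)+S$ near $B_1\setminus B_0$.

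Apply Proposition \ref{prop:defect} to the manifold $M\setminus B_0$, with $D=R-\Ric(g)$, $T=D-S$ and $V=M\setminus B_1$. The resulting metric $g'$ extends by $g$ over $B_0$. It is as close to $g$ as we wish, and in particular we may assume $g'<2g$. Outside $B_0$ the form $\Ric(g')+S$ is positive on a hyperplane at each point, and on this hyperplane $\Ric(g')>2\Lambda g>\Lambda g'$. On $B_0$ the same inequality holds on the whole tangent space. The min-max principle concludes the proof.
\end{proof}

\subsection{Prescribing the eigenvalues}

We now apply Proposition \ref{prop:twist} to planes spanned by eigenvectors.

\begin{proof}[Proof of Theorem \ref{thm:eigenvalues}]
Let $\nu_1,\dots,\nu_n$ be the list in which each $\mu_i$ appears $\rk(E_i)$ times. We may assume that it is not identically zero. The sum $\nu>0$ of its positive entries is also the sum of the absolute values of its negative entries. Fix a small $\delta\in(0,1)$, and finitely many smooth functions $\psi$, each compactly supported in a ball, whose squares add up to $1$.

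Consider triples consisting of a metric $h$, an $h$--orthogonal splitting $(F_i)$ homotopic to $(E_i)$, and a function $c>0$. To such a triple we attach the form $X=c\sum_i\mu_ih_{F_i}$. We claim that, for each $\psi$, one can pass to a new triple with function $c+(1-\delta)\psi^2$, in such a way that the new metric is arbitrarily close to $h$ and $\Ric(h)-X$ changes arbitrarily little. Granting this, we start from $(g,(E_i),\delta)$ and use each $\psi$ once. We end with $c=1$, and with $\Ric(g')-\sum_i\mu_ig'_{E'_i}$ arbitrarily close to $\Ric(g)-\delta\sum_i\mu_ig_{E_i}$. For small $\delta$ this proves the Theorem.

Over the ball containing $\supp(\psi)$, choose an $h$--orthonormal coframe $(e^l)$ adapted to the splitting, so that $X=\sum_lx_l\,e^l\otimes e^l$ with $x_l=c\nu_l$. We go through all pairs $(j,k)$ with $\nu_j>0>\nu_k$, one at a time. For each pair, apply Proposition \ref{prop:twist} with
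\[ (a,b)=(e^j,e^k),\qquad z=\frac{x_j-x_k}{2}>0,\qquad s=\psi\sqrt{(1-\delta)\,\nu_j|\nu_k|/\nu}, \]
and call the resulting homotopy $(h_t,z_t)$. Write $z_t=|z_t|e^{2i\vartheta_t}$, where $\vartheta_t$ is continuous in $t$ and $\vartheta_0=0$. Rotate the coframe by replacing $e^j+ie^k$ with $e^{i\vartheta_t}(e^j+ie^k)$. This is a homotopy of coframes, constant outside $\supp(\psi)$. In the final coframe the form $X+\Sigma(z_1-z)$ is diagonal. Its $j$th and $k$th entries are $x_j+s^2$ and $x_k-s^2$, and the others are unchanged.

Let $I$ be the positive $h$--self-adjoint automorphism with $h_1=h(I\cdot,I\cdot)$. Pulling back the final coframe by $I$ makes it $h_1$--orthonormal. We take $h_1$, this coframe, and the pull-back of $X+\Sigma(z_1-z)$ as the new $h$, $(e^l)$ and $X$. The diagonal entries do not depend on the tolerance used in Proposition \ref{prop:twist}, and $I$ tends to the identity with that tolerance. Hence $\Ric(h)-X$ has changed arbitrarily little. Each $x_l$ still has the sign of $\nu_l$, so we can move on to the next pair.

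After all pairs have been used, each $x_l$ has changed by $(1-\delta)\psi^2\nu_l$. The final coframe defines a splitting that agrees with $(F_i)$ outside $\supp(\psi)$ and is homotopic to it. This proves the claim.
\end{proof}

For the converse in Corollary \ref{cor:cones} we need a standard fact.

\begin{lemma}\label{lem:weak}
If smooth metrics $g_j$ converge in $C^1$ to a smooth metric $g$, then $\Ric(g_j)\to\Ric(g)$ and $\scal(g_j)\to\scal(g)$ as distributions in any chart.
\end{lemma}

\begin{proof}
By Equation (\ref{eq:ricci}) and the Leibniz rule, both curvatures have the form $\sum_k\partial_k\big(P^k(g,\partial g)\big)+P^0(g,\partial g)$, with $P^0,\dots,P^n$ smooth.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cones}]
Suppose that $\mu\in\Omega$ has zero sum. Given a metric $g$, split $TM$ orthogonally into trivial line bundles, and apply Theorem \ref{thm:eigenvalues} to the numbers $\Lambda\mu_i$. For small $\eps$, the eigenvalues of $\Ric(g')$ differ from $\Lambda\mu$ by an amount that is bounded independently of $\Lambda$. Since $\Omega$ is an open cone, they lie in $\Omega$ when $\Lambda$ is large.

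Suppose instead that $\Omega$ misses the hyperplane. Then any metric with Ricci eigenvalues in $\Omega$ has $\scal>0$ everywhere or $\scal<0$ everywhere. By Lemma \ref{lem:weak}, a metric whose scalar curvature changes sign is not a $C^1$--limit of these.
\end{proof}

\section{Appendix: the limits of flexibility}

\subsection{The hypotheses}

On a surface the Ricci tensor is a multiple of the metric and cannot be indefinite, although the $2$--torus has forms of signature $(1,1)$. The assumption $n\geq3$ is therefore necessary. It enters only through the choice of $\xi$ in Proposition \ref{prop:twist}.

Theorem \ref{thm:existence} fails for both definite signatures, since Lemma \ref{lem:weak} shows that $\Ric\geq0$ and $\Ric\leq0$ are $C^1$--closed conditions. In our argument indefiniteness is used in the inequality $|z|>|\tau|$ of Lemma \ref{lem:schur}. On a definite plane, increasing $|z|$ would push an eigenvalue through zero. In particular, the method gives no new information about positive Ricci curvature and no new proof of Lohkamp's theorem.

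\subsection{Failure of ampleness}

Recall that a relation is \emph{ample} if, in each principal subspace, every component of the relation has the whole subspace as its convex hull \cite{Gr,EM}. Fix a $2$--jet of a metric and a unit covector $\alpha$, and vary the second derivative in the direction $\alpha\otimes\alpha$. By Equation (\ref{eq:ricci}), the Ricci tensor changes by
\[ B+(\tr B)\,\alpha\otimes\alpha, \]
where $B$ is an arbitrary symmetric form with $\alpha^\sharp$ in its kernel. If $\alpha^\sharp$ is an eigenvector of the Ricci tensor, it remains one throughout this principal subspace. Its eigenvalue is a non-constant affine function there, and it cannot vanish on the relation. Every component is then contained in a half-space, so the relation is not ample.

This restricts each single oscillation. It does not restrict a sequence of them in which each direction is chosen in terms of the curvature produced by the previous one, as in Lemma \ref{lem:oneSide}.

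\end{document}
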